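# Gluck twists of twist-roll spun knots: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naylor and Schwartz proved that the Gluck twist of any twist-roll spin of an unknotting number one knot is diffeomorphic to $S^4$. We give a short, elementary proof. The Gluck twist does not change when a pair of parallel strands of the knot is passed through itself, and this move undoes any knot of unknotting number one. A further argument shows that the move undoes every knot, so the hypothesis on the unknotting number can be dropped.

## 1. Introduction

We work in the smooth category and smooth corners without comment. For a knot $K\subset S^3$, let $S_{m,n}(K)\subset S^4$ be its $m$-twist $n$-roll spin.

**Theorem A** (Naylor–Schwartz [NS]). *If $K$ has unknotting number one, then the Gluck twist of $S_{m,n}(K)$ is diffeomorphic to $S^4$ for all $m,n\in\mathbb Z$.*

**Previous results.** Gluck [Gl] proved that spun knots have standard Gluck twists. Gordon [Go] and Pao [P] proved the same for twist spun knots, and Litherland [L] reduced twist-roll spins of torus knots to that case. The proof of Theorem A in [NS] has four steps.

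1. A regular homotopy is constructed from $S_{m,n}(K)$ to the unknot, with one finger move and one Whitney move.
2. By a theorem of Joseph, Klug, Ruppik and Schwartz [JKRS], one stabilization of such a sphere is an unknotted torus.
3. By a theorem of Iwase [I], the Gluck twist is a multiplicity one logarithmic transformation on this torus.
4. By a theorem of Montesinos [M], the result is $S^4$.

Dukes [D] recently repaired a gap in the proof of the theorem used in step 2, by studying a group action on arcs in a four-marked sphere. I know of no other proof of Theorem A.

**What is new.** Sections 2–4 prove Theorem A without any of these four steps. They also do not use the twist spun case, Cerf's theorem or Kirby calculus. The four-dimensional input is a framing count, $1-1=0$, and the fact that a crossing change of an arc becomes an isotopy in dimension four. Section 5, which is not needed for Theorem A, adds a three-dimensional argument and proves the following. To my knowledge it was not previously known.

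**Theorem B.** *For every knot $K\subset S^3$ and all $m,n\in\mathbb Z$, the Gluck twist of $S_{m,n}(K)$ is diffeomorphic to $S^4$.*

**Sources of the ideas.** The opposite framings at the two poles of a Gluck twist are well known. They appear in its handle descriptions [AY] and in the account of Iwase's theorem in [NS]. That homotopic arcs in a 4-manifold are isotopic is classical, and is used throughout [JKRS]. The 4-move relation in Section 5 comes from Dabkowski and Sahi [DS]; see also [BHT].

## 2. Gluck twists and spinning

Let $S$ be a 2-sphere with neighborhood $S^2\times D^2$ in the interior of an oriented 4-manifold $W$. The *Gluck twist* $W_S$ is obtained by removing this neighborhood and regluing it by $\tau(x,\theta)=(r_\theta(x),\theta)$. Here $r_\theta$ is the rotation of $S^2$ through the angle $\theta$ about the axis through the poles.

**Lemma 1.** *Let $\Delta\subset W$ be a properly embedded disk meeting $S$ transversely in exactly two points, of any signs. Then $\partial\Delta$ bounds a properly embedded disk in $W_S$ that induces the same framing on $\partial\Delta$ as $\Delta$ does.*

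*Proof.* Isotope the parametrization of $S^2\times D^2$ so that $\Delta$ meets it in the fibers over the two poles. The map $\tau$ fixes the boundaries of these fibers pointwise, so the pieces of $\Delta$ reassemble to a disk $\Delta'\subset W_S$.

The normal bundle of $\Delta'$ is obtained from that of $\Delta$ by cutting along the two circles and regluing by $dr_\theta$. Each regluing changes the relative Euler number by $\pm1$. The sign does not depend on the orientation of the disk, since reversing it also reverses the orientation of the normal bundle. We may therefore orient both fibers as $D^2$, and their normal planes as tangent planes of $S^2$. The rotation $r_\theta$ turns these oriented planes through $\theta$ at one pole and through $-\theta$ at the other. So the two changes cancel. ∎

We recall Litherland's construction [L]; see also [HKM, §2]. Let $N$ be a closed tubular neighborhood of $K$, and let $B_0\subset\operatorname{int}N$ be a small ball centered on $K$. Take a collar $(\mathbb R^2/\mathbb Z^2)\times[0,1]$ of $\partial N$ in $N\setminus(K\cup B_0)$, with $\partial N$ at level $1$. For $\gamma\in\mathbb Z^2=H_1(\partial N)$, define $g\colon S^3\to S^3$ by
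$$g(x,r)=(x+\beta(r)\gamma,\ r)$$
on the collar and by the identity elsewhere. Here $\beta$ is smooth, equal to $0$ near $0$ and to $1$ near $1$. Put $B^3=S^3\setminus\operatorname{int}B_0$ and $\kappa=K\cap B^3$. Then
$$(S^4,S_\gamma(K))=\big((B^3,\kappa)\times_g S^1\big)\ \cup\ \big((\partial B^3,\partial\kappa)\times D^2\big),\tag{1}$$
where $\times_g S^1$ denotes the mapping torus.

If $\mu$ and $\lambda$ are the meridian and the Seifert longitude, then $S_{m,n}(K)=S_{m\mu+n\lambda}(K)$. Cutting (1) along two pages gives the description by two copies of $(B^3,\kappa)\times I$ used in [NS]. We write $X(K,\gamma)$ for the Gluck twist of $S^4$ along $S_\gamma(K)$.

**Lemma 2.** *If $U$ is the unknot, then $X(U,\gamma)\cong S^4$ for every $\gamma$.*

*Proof.* The exterior of $N$ is a solid torus, and translations of its boundary extend to rotations of it. Let $g_t$ be $(x,r)\mapsto(x+t\beta(r)\gamma,r)$ on the collar, rotation by $t\gamma$ on the exterior, and the identity elsewhere. This is an isotopy from the identity to $g$, fixed on $U\cup B_0$. Hence $S_\gamma(U)$ is the ordinary spin of an unknotted arc, which is the unknotted sphere. The map $\tau$ extends over its exterior $B^3\times S^1$ by the same formula. ∎

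## 3. Passing a tube through itself

A *tube* for $K$ is an embedding $h\colon D^2\times I\to S^3$ with $h^{-1}(K)=\{p,q\}\times I$, where $p\ne q$ are interior points of $D^2$. We use the same word for its image. There is no condition on the orientations of the two strands.

A *tube move* passes one short piece of the tube through another, carrying the two strands along. In other words, it is a crossing change of the core of the tube with itself. It takes place in a ball that meets the tube and the knot only in those two pieces. Write $K\sim K'$ if $K$ and $K'$ are related by isotopies and tube moves.

**Proposition 3.** *If $K_1$ is obtained from $K_0$ by a tube move, then for every $\gamma_0$ there is a $\gamma_1$ with $X(K_0,\gamma_0)\cong X(K_1,\gamma_1)$.*

*Proof.* Let $h_0$ be the tube. Thicken its two end disks and the part of $K_0$ outside it to a compact 3-manifold $H_0$. Do this so that the tube is a 1-handle attached to $H_0$, and $K_0$ lies in the interior of $H=H_0\cup\operatorname{im}h_0$. Put $E=S^3\setminus\operatorname{int}H_0$.

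The move is a family of immersions $h_t\colon D^2\times I\to E$, stationary near $D^2\times\partial I$, with $h_0$ and $h_1$ embeddings. All double points of $h_t$ are between $D^2\times I_1$ and $D^2\times I_2$, for two disjoint closed intervals $I_1,I_2\subset\operatorname{int}I$.

Let $e\colon H\to S^3$ be the embedding equal to the identity on $H_0$ and to $h_1h_0^{-1}$ on the tube. Then $K_1=e(K_0)$. Construct (1) for $K_0$ with $N\subset\operatorname{int}H$. Construct it for $K_1$ by transporting all choices by $e$, so that $\gamma_1=e_*\gamma_0$. Write $X_i=X(K_i,\gamma_i)$ for $i=0,1$.

*Step 1: a common piece.* The manifold
$$\big((H\setminus\operatorname{int}B_0)\times_gS^1\big)\cup(\partial B_0\times D^2)\tag{2}$$
contains the spun sphere in its interior. Let $R$ be its Gluck twist along that sphere, so $\partial R=\partial H\times S^1$. Let $M_i$ be the closure of $E\setminus\operatorname{im}h_i$. Since $g$ is supported in $N$,
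$$X_i=(M_i\times S^1)\cup R,$$
glued by the identity for $i=0$ and by $e\times\mathrm{id}$ for $i=1$.

*Step 2: transfer a 2-handle.* Write $S^1=A\cup A'$ as a union of two closed arcs meeting at their endpoints, and choose $s_0\in\operatorname{int}A'$. The cross-section $h_0(D^2\times\{\tfrac12\})$, placed in the page $s_0$, is a properly embedded disk in (2). It is framed by the $I$ and $S^1$ directions, and it meets the spun sphere transversely in two points.

By Lemma 1, its boundary bounds a disk in $R$ with the same framing. A tubular neighborhood of this disk gives an embedding
$$\nu\colon D^2\times I\times A'\to R$$
that meets $\partial R$ exactly along $\partial D^2\times I\times A'$ and equals $h_0\times\mathrm{id}$ there. Let $R_0$ be the closure of $R\setminus\operatorname{im}\nu$.

In $X_i$, the 2-handle $\operatorname{im}\nu$ is attached to $M_i\times S^1$ by $h_i\times\mathrm{id}$. Their union is therefore identified with
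$$W_i=(M_i\times S^1)\cup(\operatorname{im}h_i\times A')\ \subset\ E\times S^1 .$$
This is the closure of the complement of the image of
$$F_i=h_i\times\mathrm{id}\colon D^2\times I\times A\to E\times S^1,$$
and that image is just a thickened arc.

Thus $X_i=W_i\cup_{f_i}R_0$ for gluing maps $f_i\colon\partial R_0\to\partial W_i$. By construction, $f_1f_0^{-1}$ is the identity on the part of $\partial W_0$ lying in $\partial E\times S^1$. On the rest of $\partial W_0$, which lies in $\operatorname{im}F_0$, it is $F_1F_0^{-1}$. It suffices to find a diffeomorphism $\Phi$ of $E\times S^1$, equal to the identity on the boundary, with $\Phi F_0=F_1$.

*Step 3: move the arc.* Choose increasing affine embeddings $\phi_u\colon A\to A$, depending smoothly on $u\in I$, such that

- $\phi_u=\mathrm{id}$ for $u$ near $\partial I$;
- $\phi_u(A)\cap\phi_{u'}(A)=\emptyset$ whenever $u\in I_1$ and $u'\in I_2$.

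Then
$$(z,u,s)\longmapsto\big(h_t(z,u),\ \phi_u(s)\big)$$
is an embedding for every $t$, because the last coordinate separates all double points of $h_t$. For $t=0,1$ it is isotopic to $F_t$, by linear interpolation between $\phi_u$ and the identity. Together these give an isotopy from $F_0$ to $F_1$ that is stationary near $D^2\times\partial I\times A$. The isotopy extension theorem provides $\Phi$. ∎

Lemma 2 and Proposition 3 give:
$$\text{if }K\sim U,\text{ then }X(K,\gamma)\cong S^4\text{ for every }\gamma.\tag{3}$$

## 4. Proof of Theorem A

A *band sum* of a two-component link $L$ is a knot obtained by surgery along any embedded band joining the two components. We regard the core of the band as a proper arc in the exterior of $L$.

**Lemma 4.**

(a) *Let $K$ be a band sum of $L$ whose core is homotopic to an embedded arc $\alpha$ in the exterior of $L$, with endpoints allowed to move on the boundary. Then $K\sim K'$ for some band sum $K'$ with core $\alpha$.*

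(b) *If $K'$ is obtained from $K$ by a* 4-move, *that is, by giving the two strands of a tube two full twists of either sign, then $K\sim K'$.*

*Proof.* (a) Motions of the endpoints are realized by isotopies that slide the feet of the band along $L$ and rotate them around $L$. A generic homotopy with fixed endpoints consists of isotopies and finitely many crossing changes of the core with itself. A thin neighborhood of the core is a tube, so these crossing changes are tube moves.

(b) Make the tube thinner. By an isotopy inside the original tube, give it a small curl and a compensating full twist. A tube move reverses the crossing of the curl, changing its writhe by $2$. Pulling the tube straight now leaves two full twists. Their sign is determined by the choice of curl. ∎

**Lemma 5.** *If $K$ is a band sum of the Hopf link, then $K\sim U$.*

*Proof.* The pretzel knots $P(1,1,k)$, $k\in\mathbb Z$, are the band sums of the Hopf link along one fixed core. The third column of the pretzel is the band, with $k$ half twists.

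The exterior of the Hopf link is $T^2\times I$, in which any two arcs joining the two boundary components are homotopic through such arcs. By Lemma 4(a), $K\sim P(1,1,k)$ for some $k$. By Lemma 4(b), we may take $k\in\{-2,-1,0,1\}$.

For $k=-1,0$ this knot is the unknot. For $k=-2,1$ it is a trefoil, the closure of a 2-braid $\sigma^{\pm3}$. A 4-move turns that into the closure of $\sigma^{\mp1}$, which is the unknot. ∎

*Proof of Theorem A.* Changing a crossing of a knot is the same as banding one strand of the crossing to a small meridian circle of the other. The unknot together with a meridian is the Hopf link. So a knot of unknotting number one is a band sum of the Hopf link. Apply Lemma 5 and (3). ∎

## 5. Arbitrary knots

For a general knot, the band lies in a complement with nonabelian fundamental group. We show that, up to tube moves, only its class in the abelianization matters. In this section a *meridian* in a knot group means any conjugate of $\mu$ or of $\mu^{-1}$.

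**Lemma 6.** *Let $Q$ be a quotient of a knot group. Suppose that, for all meridians $a$ and $b$, the following hold in $Q$:*

(i) *$(ab)^2$ commutes with $a$;*

(ii) *$ab$ commutes with all of its conjugates.*

*Then $Q$ is cyclic, generated by $\mu$.*

*Proof.* Let $a=a_1,\dots,a_\ell$ be Wirtinger generators, and put $v_i=a_ia^{-1}$. The commutator subgroup $Q'$ is the normal closure of the $v_i$. By (ii), the normal closure of each single $v_i$ is abelian. So $Q'$ is a product of finitely many abelian normal subgroups, and hence is solvable. It suffices to prove that $V=Q'/Q''$ is zero.

Regard $V$ as a $\mathbb Z[t^{\pm1}]$-module, with $t$ acting as conjugation by $a$. It is generated by the $v_i$. The quotient of $Q/Q''$ by $(t-1)V$ is a central extension of a cyclic group, so it is abelian. Hence $V=(t-1)V$.

Apply (i) with $b=a_i^{-1}$ and with $b=a_i$. Since
$$(aa_i^{-1})^2=v_i^{-2},\qquad (aa_i)^2=(av_ia^{-1})(a^3v_ia^{-3})\,a^4,$$
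we obtain $2(t-1)v_i=0$ and $(t-1)(t^2+1)v_i=0$. Therefore
$$(t-1)^3=(t-1)(t^2+1)-2t(t-1)$$
annihilates $V$, and $V=(t-1)^3V=0$. ∎

**Proposition 7.** *If $K$ is obtained from $J$ by a crossing change, then $K\sim J$.*

*Proof.* As above, $K$ is a band sum of $J$ and the boundary of a small meridian disk. Let $B$ be a thin regular neighborhood of the union of this disk and an arc of $J$ running from it to the foot of the band on $J$. Then $B$ is a ball that meets $J$ in an unknotted arc and meets the band only in its two ends. We keep everything inside $B$ fixed.

Put $Y_J=S^3\setminus(J\cup\operatorname{int}B)$. Then $G=\pi_1(Y_J)$ is the knot group of $J$. Fix a path in $\partial B\setminus J$ joining the two points where the core of the band leaves $B$. Closing up along this path, each arc in $Y_J$ between these points represents an element $w\in G$. Every element is represented by a properly embedded arc.

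Let $\mathcal K_J(w)$ be the set of $\sim$-classes of the knots obtained by running the band along such an arc, with any number of half twists. By Lemma 4(a), this set does not depend on the arc chosen to represent $w$. The set
$$G_1=\{r\in G:\ \mathcal K_J(w_1rw_2)=\mathcal K_J(w_1w_2)\text{ for all }w_1,w_2\in G\}$$
is a normal subgroup of $G$. We show that $G/G_1$ satisfies the hypotheses of Lemma 6.

*Step 1: moves on $J$ give elements of $G_1$.* Let $C$ be a tube for $J$ disjoint from $B$. Change $J$ to a knot $J'$, inside a region $\Omega$, in one of two ways.

- **Type I.** Perform a 4-move in $C$, and put $\Omega=C$.
- **Type II.** Choose an embedded arc $\delta\subset\operatorname{int}Y_J$ that meets $C$ only in its endpoints, which lie on the side of $C$ at different heights. Let $B'$ be a thin ball neighborhood of the union of $\delta$ and the two cross-sections at its ends. It meets $C$ in two parallel pieces. By a tube move in $B'$, make these pieces twist once fully around each other. Put $\Omega=C\cup B'$.

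The group $\Gamma=\pi_1(Y_J\setminus\Omega)$ maps to both $G$ and $\pi_1(Y_{J'})$. The map to $G$ is onto. Indeed, loops can be pushed off $C$ because its two strands are straight, and then off the thin neighborhood of $\delta$ by general position.

If the band avoids $\Omega$, then $C$ is also a tube for the band sum, and the same move can be performed on the band sum. Hence $\mathcal K_J(w)=\mathcal K_{J'}(w)$ for all $w\in\Gamma$. If $r\in\Gamma$ is trivial in $\pi_1(Y_{J'})$, then for all $w_1,w_2\in\Gamma$,
$$\mathcal K_J(w_1rw_2)=\mathcal K_{J'}(w_1rw_2)=\mathcal K_{J'}(w_1w_2)=\mathcal K_J(w_1w_2).$$
So the image of $r$ in $G$ belongs to $G_1$.

*Step 2: the relations.* Both types of move insert $k$ full twists in two vertical strands of a cylinder. For type I, the cylinder is $C$, the strands belong to $J$, and $k=2$. For type II, the cylinder is $B'$, the strands are the two pieces of $C$, and $k=1$.

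Let $x,y$ be the standard loops around the two strands in the bottom disk of the cylinder, so that $xy$ is its boundary. Let $x'$ be the copy of $x$ in the top disk, based by a vertical path on the side. Push these loops slightly out of $\Omega$ and join them to the base point by a common path, so that they lie in $\Gamma$.

Before the move, $x'=x$. After it, $x'=(xy)^kx(xy)^{-k}$, for the appropriate direction of twisting. Applying Step 1 to $r=(x')^{-1}(xy)^kx(xy)^{-k}$ shows that
$$x\text{ commutes with }(xy)^k\text{ in }G/G_1.\tag{4}$$

Now let $a,b\in G$ be any meridians. Represent them by the boundaries of two small disks transverse to $J$, joined by disjoint embedded tails to a common point near the base point and outside $B$. Widen the tails to strips, with a half twist if needed to match the orientations of the two disks. The union is a disk meeting $J$ twice. Thickening it gives a tube $C$ whose standard loops are $a$ and $b$. For the type I move on $C$, statement (4) is condition (i).

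For a type II move on the same tube, the pair $(x,y)$ is simultaneously conjugate in $G$ to
$$\big((ab)^{\pm1},\ w(ab)^{\pm1}w^{-1}\big),$$
where $w$ is the class of $\delta$ closed up along the side of $C$. Every $w\in G$ occurs, since $\pi_1(Y_J\setminus C)\to G$ is onto. With $k=1$, statement (4) says that $x$ and $y$ commute. This is condition (ii).

*Step 3: conclusion.* By Lemma 6, $G/G_1$ is generated by a meridian $\mu$, which we may take to lie on $\partial B\setminus J$. So the class of $K$ belongs to $\mathcal K_J(\mu^j)$ for some $j$.

Represent $\mu^j$ by an embedded arc in a thin collar of $\partial B$. The whole band then lies in a slightly larger ball that still meets $J$ in an unknotted arc. Thus $K\sim J\#K_0$, where $K_0$ is a band sum of the Hopf link.

By Lemma 5, $K_0\sim U$. The same moves give $J\#K_0\sim J\#U=J$: keep the summand $J$ in a tiny ball, and slide it along the knot out of the way before each move. ∎

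*Proof of Theorem B.* Every knot can be unknotted by crossing changes. So $K\sim U$ by Proposition 7, and (3) applies. ∎

**Remarks.**

1. It is shown in [NS, §2] that each twisted double $\mathcal D_{m,n}(K)$ of Gompf's contractible manifolds $C_m(K)$ is diffeomorphic either to $S^4$ or to the Gluck twist of $S_{0,n}(K)$. By Theorem B, these twisted doubles are standard for every knot $K$.
2. Nakanishi's conjecture that 4-moves alone unknot every knot (see [A]) is neither used nor proved here.

## References

[A] N. Askitas, *The 4-move kills the Alexander polynomial*, arXiv:2606.24268.

[AY] S. Akbulut and K. Yasui, *Gluck twisting 4-manifolds with odd intersection form*, arXiv:1205.6038.

[BHT] M. Brittenham, S. Hermiller and R. Todd, *4-moves and the Dabkowski–Sahi invariant for knots*, arXiv:1209.6240.

[D] J. Dukes, *The missing twist: Whitney disks for 2-knots of Casson–Whitney number one*, arXiv:2612.00197.

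[DS] M. Dabkowski and R. Sahi, *New invariant of 4-moves*, J. Knot Theory Ramifications 16 (2007), 1261–1282.

[Gl] H. Gluck, *The embedding of two-spheres in the four-sphere*, Trans. Amer. Math. Soc. 104 (1962), 308–333.

[Go] C. McA. Gordon, *Knots in the 4-sphere*, Comment. Math. Helv. 51 (1976), 585–596.

[HKM] M. Hughes, S. Kim and M. Miller, *Branched covers of twist-roll spun knots and turned twisted tori*, arXiv:2402.11706.

[I] Z. Iwase, *Dehn-surgery along a torus $T^2$-knot*, Pacific J. Math. 133 (1988), 289–299.

[JKRS] J. Joseph, M. Klug, B. Ruppik and H. Schwartz, *Unknotting numbers of 2-spheres in the 4-sphere*, J. Topol. 14 (2021), 1321–1350.

[L] R. A. Litherland, *Deforming twist-spun knots*, Trans. Amer. Math. Soc. 250 (1979), 311–331.

[M] J. M. Montesinos, *On twins in the four-sphere I*, Quart. J. Math. Oxford 34 (1983), 171–199.

[NS] P. Naylor and H. Schwartz, *Gluck twisting roll spun knots*, Algebr. Geom. Topol. 22 (2022), 973–990. Section numbers refer to arXiv:2009.05703.

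[P] P. S. Pao, *Nonlinear circle actions on the 4-sphere and twisting spun knots*, Topology 17 (1978), 291–296.
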